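\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newcommand{\tom}{\mathbb{T}^\omega}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title[Centered cubes and the $L\log L$ endpoint]{Centered cubes in high and infinite dimensions:\\ the $L\log L$ endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the centered Hardy--Littlewood maximal operator for cubes in $\R^d$ satisfies Wiener's $L\log L$ inequality with a constant independent of $d$. Its $L^p$ norm is therefore comparable to $p/(p-1)$, uniformly in $d$ and $p>1$. This is the sharp form of Bourgain's dimension-free theorem, and it holds although the weak type $(1,1)$ constants are unbounded. On the infinite-dimensional torus, we show that the centered Rubio de Francia basis has a maximal operator bounded on $L^p$ for all $p>1$, and that it differentiates $L(\log L)^\alpha$ if and only if $\alpha\ge1$. Finally, we improve the Stein--Str\"omberg weak type $(1,1)$ bound for cubes from $O(d\log d)$ to $O(d)$.
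\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Rubio de Francia devised a sequence of boxes $V_0\supset V_1\supset\cdots$ to serve as the cubes of the infinite-dimensional torus $\tom$ (see Subsection~\ref{sub:bases}). Their dyadic translates form a basis $\mathcal R_0$ whose maximal operator is of weak type $(1,1)$ \cite{FR}. The basis $\mathcal R$ of all translates behaves very differently. It does not differentiate $L^\infty$ \cite{Ko}, and Kosz, Mart\'inez-Perales, Paternostro, Rela and Roncal \cite{KMPRR} showed that its maximal operator is unbounded on every $L^p$, $p<\infty$, even with a Muckenhoupt weight. Positive results for intermediate bases are given in \cite{KMPRR,KRR}, but those bases are not translation invariant.

The counterexamples rely on boxes that are far from being centered at the point under consideration. This suggests the following question.
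\begin{itemize}
\item For which functions of infinitely many variables do the maximal theorem and the differentiation theorem hold with \emph{centered} cubes?
\end{itemize}

At its core is a classical problem, that of estimating
\[
M_df(x):=\sup_{r>0}\frac1{(2r)^d}\int_{x+(-r,r)^d}|f(y)|\,dy,\qquad x\in\R^d,
\]
uniformly in $d$. Such bounds on $L^p$ were found for $p>3/2$ by Bourgain \cite{B86} and Carbery \cite{Ca}, and for all $p>1$ by Bourgain \cite{B14}; see the survey \cite{DGM}. At $p=1$ they fail. Aldaz \cite{Al} proved that the weak type $(1,1)$ constant $\Theta_d$ of $M_d$ tends to infinity, Aubrun \cite{Au} gave a rate, and Iakovlev and Str\"omberg \cite{IS} obtained $\Theta_d\gtrsim d^{1/4}$.

Near $L^1$, the main consequence of a weak type $(1,1)$ bound for a maximal operator $M$ is Wiener's $L\log L$ inequality \cite{Wi}, which we write as
\begin{equation}\label{W}
\int (Mf-C\lambda)_+\,dx\le C\int|f|\log^+\frac{|f|}{\lambda}\,dx,\qquad\lambda>0.
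\end{equation}
Our main result is that this consequence survives in high dimensions.

\begin{theorem}\label{thm:cubes}
There is an absolute constant $C$ such that $M_d$ satisfies \eqref{W} for every $d\in\mathbb N$. Moreover, for all $d\in\mathbb N$ and $p\in(1,\infty)$,
\[
\frac1C\,\frac p{p-1}\le\|M_d\|_{L^p(\R^d)\to L^p(\R^d)}\le C\,\frac p{p-1}.
\]
\end{theorem}

To our knowledge, neither the endpoint inequality nor this rate of growth was known uniformly in $d$. The proof does not use \cite{B14}, so it also gives a new proof of Bourgain's theorem. We carry it out directly on $\tom$. Given a nondecreasing sequence $\mathbf d=(d_n)_{n\ge0}$ of positive integers, let $\mathcal Q_{\mathbf d}$ be the centered basis generated by the sets
\[
(-r,r)^{d_n}\times\T^{d_n,\omega},\qquad n\ge0,\quad 2^nr\in[\tfrac15,\tfrac25].
\]
Thus all small radii occur, and the number of active variables may grow arbitrarily fast. Let $\mathcal R_c$ be the \emph{centered Rubio de Francia basis}, which assigns to $x$ the translates of the $V_m$ with center $x$.

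\begin{theorem}\label{thm:torus}
The following operators satisfy \eqref{W} with an absolute constant:
\begin{enumerate}
\item $M^{\mathcal Q_{\mathbf d}}$, for every $\mathbf d$;
\item $M^{\mathcal R_c}$.
\end{enumerate}
Hence they are bounded on $L^p(\tom)$ for all $p>1$. The basis $\mathcal R_c$ differentiates $L\log L(\tom)$, and so does $\mathcal Q_{\mathbf d}$ if $d_n\to\infty$.
\end{theorem}

For $\mathcal R_c$ the power of the logarithm is optimal.

\begin{theorem}\label{thm:counter}
There is $f\ge0$ which belongs to $L(\log L)^\alpha(\tom)$ for every $\alpha\in[0,1)$ and whose upper derivative with respect to $\mathcal R_c$ is infinite almost everywhere. Thus $\mathcal R_c$ differentiates $L(\log L)^\alpha(\tom)$ if and only if $\alpha\ge1$, and $M^{\mathcal R_c}$ is not of weak type $(1,1)$.
\end{theorem}

It remains to ask how badly the estimate fails on $L^1(\R^d)$ itself. Stein and Str\"omberg \cite{SS} proved the weak type bound $O(d\log d)$ for every symmetric convex body. Naor and Tao \cite{NT} extended it to a class of metric measure spaces, in which it is optimal. Much better bounds are now available for Euclidean balls \cite{SpSt,WYZ}, but we know of no earlier improvement for cubes.

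\begin{theorem}\label{thm:weak}
There is an absolute constant $C$ such that $\Theta_d\le Cd$ for all $d\in\mathbb N$.
\end{theorem}

We now describe the idea behind Theorem~\ref{thm:cubes}. Changing the radius by a factor $1+1/d$ changes the volume of a cube by a bounded factor, so about $d$ radii per dyadic scale control $M_d$. We show that $d$ can be replaced by an effective dimension depending on the function. If the function is at most $e^h$ times the ambient level, then about $h/\log h$ radii suffice. The reason is a one-variable fact, Lemma~\ref{lem:key}: an averaging operator remains a contraction on $L^{1+1/h}$ under complex perturbations of size $c(\log h)/h$. Contractivity passes to tensor powers without loss. A jump of size $h$ in the logarithm of the dyadic martingale of the function then affects about $\log h$ scales, each at cost $h/\log h$, and the total cost is the entropy.

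Several ingredients have earlier sources. Holomorphic families of product operators were brought into this problem by Bourgain \cite{B14}, through a theorem of Pisier \cite{Pi}. Random partitions were used to localize maximal functions in \cite{NT}. The proof of Theorem~\ref{thm:torus}(2) represents averages by martingales, in the spirit of Rota \cite{Ro}. Theorem~\ref{thm:counter} adapts the recursive scheme of Ornstein \cite{Or}, in the form given by Tao \cite{Ta}. The proof of Theorem~\ref{thm:weak} uses the P\'olya urn proof of the transience of $\mathbb Z^3$ \cite{LP}.

\medskip
\noindent\textbf{Structure of the paper.} Section~\ref{sec:prelim} fixes notation and records standard facts on entropy. Theorems~\ref{thm:cubes} and~\ref{thm:torus}(1) are proved in Section~\ref{sec:cubes}, the results on $\mathcal R_c$ in Section~\ref{sec:rdf}, and Theorem~\ref{thm:weak} in Section~\ref{sec:weak}. Section~\ref{sec:open} lists what is left open.

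\section{Preliminaries}\label{sec:prelim}

All constants $c,C>0$, and those implicit in $\lesssim$, are absolute.

\subsection{Centered bases on \texorpdfstring{$\tom$}{the torus}}\label{sub:bases}

Let $\T=\R/\mathbb Z$, let $dx$ be the normalized Haar measure on $\tom=\T^{\mathbb N}$, and write $\tom=\T^n\times\T^{n,\omega}$. The centered basis $\mathcal B$ generated by a family of boxes $U$ centered at $0$ assigns to $x$ the sets $x+U$, and
\[
M^{\mathcal B}f(x):=\sup_U\frac1{|U|}\int_{x+U}|f|.
\]
It \emph{differentiates} a class of functions if, for each $f$ in the class, the averages of $f$ on $x+U$ tend to $f(x)$ for a.e.\ $x$ as $U$ shrinks to $0$. The upper limit of these averages is the \emph{upper derivative}.

The Rubio de Francia boxes are $V_0=\tom$, $V_1=(0,\frac12)\times\T^{1,\omega}$ and, for $n\ge1$,
\begin{align*}
V_{n^2+j}&=(0,2^{-n})^n\times(0,2^{-j})\times\T^{n+1,\omega},&&1\le j\le n,\\
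V_{n^2+n+l}&=(0,2^{-n-1})^l\times(0,2^{-n})^{n+1-l}\times\T^{n+1,\omega},&&0\le l\le n+1.
\end{align*}
In particular $V_{n^2}=(0,2^{-n})^n\times\T^{n,\omega}$. We denote by $A_mf(x)$ the average of $f$ on the translate of $V_m$ centered at $x$, so that $M^{\mathcal R_c}f=\sup_mA_m|f|$.

\subsection{Entropy}

For $g\ge0$ on a probability space, put
\[
H(g):=\int(g\log g-g+1)\ge0.
\]
By Jensen's inequality, $H$ does not increase under conditional expectations or under convolutions with probability measures.

\begin{lemma}\label{lem:doob}
Let $N$ be a monotone sublinear operator on a probability space, with $N1\le1$ and weak type $(1,1)$ constant at most $3$. If $g\ge0$ has mean $\bar g$, then
\[
\int(Ng-4)_+\lesssim H(g),\qquad \int(Ng-4\bar g)_+\lesssim\int g\log g-\bar g\log\bar g.
\]
\end{lemma}

\begin{proof}
We have $|\{Ng>\lambda\}|\le\frac6\lambda\int_{g>\lambda/2}g$. Integration over $\lambda>4$ gives the bound $6\int g\log^+(g/2)\lesssim H(g)$. For the second estimate, apply the first to $g/\bar g$.
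\end{proof}

\begin{lemma}\label{lem:reduce}
Let $\mathcal B$ be a centered basis on $\tom$ such that
\begin{equation}\label{H}
\int(M^{\mathcal B}g-C)_+\le CH(g)\qquad\text{for all bounded }g\ge1.
\end{equation}
Then $M^{\mathcal B}$ satisfies \eqref{W}, and $\mathcal B$ differentiates $L\log L$ provided its boxes shrink to $0$. On any measure space, \eqref{W} implies $\|Mf\|_p\le C\frac p{p-1}\|f\|_p$.
\end{lemma}

\begin{proof}
To get \eqref{W}, take $g=\min\{\max\{|f|/\lambda,1\},N\}$ and let $N\to\infty$. By \eqref{W},
\[
|\{M^{\mathcal B}(f-\varphi)>2C\lambda\}|\le\int\frac{|f-\varphi|}\lambda\log^+\frac{|f-\varphi|}\lambda .
\]
If $f\in L\log L$, the right side can be made arbitrarily small with $\varphi$ continuous, and differentiation follows. Finally, multiplying \eqref{W} by $\lambda^{p-2}$ and integrating in $\lambda$ gives $\|Mf\|_p^p\le C^p\frac p{p-1}\|f\|_p^p$.
\end{proof}

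\section{Centered cubes}\label{sec:cubes}

\subsection{A contraction lemma in one variable}

We identify an integral operator on $[0,1]$ with its kernel. A kernel is \emph{doubly stochastic} if it is nonnegative and has integral $1$ in each variable. Such operators are contractions on every $L^p$. Fix a sufficiently small absolute constant $c_0>0$.

\begin{definition}
A doubly stochastic kernel $T$ is \emph{admissible} if for each $x$ there is an interval $I_x$, with $[x-\frac35,x+\frac35]\cap[0,1]\subset I_x\subset[0,1]$, such that
\[
c_0\chi_{I_x}\le T(x,\cdot)\le c_0^{-1}\chi_{I_x}.
\]
\end{definition}

\begin{lemma}\label{lem:key}
There are $c_1,\theta_0\in(0,1)$ with the following property. Let $T$ be admissible, let $S$ be a doubly stochastic kernel vanishing wherever $T$ does, and put $T_z:=T+z(S-T)$ for $z\in\mathbb C$.
\begin{enumerate}
\item If $|z|\le c_1$, then $T_z$ is a contraction on $L^2$.
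\item If $0<\theta\le\theta_0$ and $|z|\le c_1\theta\log(1/\theta)$, then $T_z$ is a contraction on $L^{1+\theta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J=[\frac25,\frac35]$, so that $T(x,y)\ge c_0\chi_J(x)$. For complex $f$ with mean $m$, Jensen's inequality gives
\[
|Tf(x)|^p\le c_0\chi_J(x)|m|^p+\int\big(T(x,y)-c_0\chi_J(x)\big)|f(y)|^p\,dy.
\]
Therefore
\begin{equation}\label{gap}
\|Tf\|_p^p\le\|f\|_p^p-\tfrac{c_0}5\,\cE,\qquad \cE:=\|f\|_p^p-|m|^p .
\end{equation}
Put $U=S-T$. Then $U1=0$, $\int Uf=0$, and $U$ has norm at most $2$ on every $L^p$. Part (1) follows by applying \eqref{gap}, with $p=2$, to functions of mean zero.

For (2), let $p=1+\theta$ and $A=\theta^{-1/4}$, with $\theta$ small. Write $F=|f|$, and normalize $f$ so that $\int F=1$ and $m\in[0,1]$. In view of \eqref{gap}, it suffices to prove
\begin{equation}\label{goal}
\|T_zf\|_p^p-\|Tf\|_p^p\lesssim\big(c_1+\theta^{1/4}\log(1/\theta)\big)\,\cE .
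\end{equation}

\emph{Step 1: quantities controlled by $\cE$.} Let $\psi(t)=t^p-1-p(t-1)\ge0$. Then $\cE=\int\psi(F)+1-m^p$, so $\int\psi(F)\le\cE$ and $1-m\le\cE$. Since $\psi''(t)\ge\theta/\max\{1,t\}$, we have $\psi(t)\ge\theta(t-1)^2/(2\max\{1,t\})$. Also $\int_{F>0}|f-F|^2/F=2(1-m)$. Hence
\[
\int\frac{|f-1|^2}{\max\{1,F\}}\le\frac{8\cE}\theta .
\]
With $f_1:=f\chi_{\{F\le A\}}$, this yields
\begin{equation}\label{dev}
\|f-1\|_1^2\lesssim\cE/\theta,\qquad\|f_1-1\|_2^2\lesssim A\cE/\theta .
\end{equation}
For $t>A$ we have $\psi(t)\ge t^p(1-e^\theta A^{-\theta})\gtrsim\theta\log(1/\theta)\,t^p$. Thus
\begin{equation}\label{tail}
\int_{F>A}F^p\lesssim\frac{\cE}{\theta\log(1/\theta)} .
\end{equation}

Write $T_zf=v+w+w'$, where $v=Tf$, $w=zUf_1=zU(f_1-1)$ and $w'=zU(f-f_1)$. By \eqref{dev} and the upper bound for $T$,
\begin{equation}\label{vw}
|v|\lesssim1,\quad |v-1|\lesssim\sqrt{\cE/\theta},\quad |w|\le2A|z|\le\frac1{2A},\quad\|w\|_2\lesssim|z|\sqrt{A\cE/\theta}.
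\end{equation}

\emph{Step 2: the large values of $f$.} Since $|v+w|\lesssim1$, estimate \eqref{tail} gives
\[
\|v+w+w'\|_p^p-\|v+w\|_p^p\lesssim\|w'\|_1+\|w'\|_p^p\lesssim|z|\int_{F>A}F^p\lesssim c_1\cE .
\]

\emph{Step 3: the remaining values.} As $\int w=0$, it remains to bound from above the integral of
\[
D:=|v+w|^p-|v|^p-p\operatorname{Re}w .
\]
Note that $|D|\lesssim|w|$ everywhere, and that by \eqref{vw}
\begin{equation}\label{small}
\sqrt{A\cE}\,\|w\|_2+A\|w\|_2^2\lesssim\theta^{1/4}\log(1/\theta)\,\cE .
\end{equation}
We estimate $\int|D|$ on three sets which cover $[0,1]$:
\[
W_1=\{|v|\ge1/A\},\qquad W_2=\{TF-|v|\ge1/A\},\qquad W_3=\{TF<2/A\}.
\]

On $W_1$ the segment from $v$ to $v+w$ stays at distance at least $1/(2A)$ from $0$. By Taylor's formula,
\[
|D|\lesssim\Big(\big||v|^\theta-1\big|+\Big|\frac v{|v|}-1\Big|\Big)|w|+A|w|^2 .
\]
Here $||v|^\theta-1|\le\theta A|v-1|\lesssim\sqrt\cE$, and
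\[
\int_{W_1}\Big|\frac v{|v|}-1\Big|^2\le2A\int(|v|-\operatorname{Re}v)\le2A(1-m)\le2A\cE .
\]
So $\int_{W_1}|D|$ is controlled by \eqref{small}. The same holds for $\int_{W_2}|D|$, by the Cauchy--Schwarz inequality, because $|W_2|\le A\int(TF-\operatorname{Re}v)=A(1-m)\le A\cE$.

If $W_3$ is nonempty, then $|v-1|\ge\frac12$ somewhere, and so $\cE\gtrsim\theta$ by \eqref{vw}. Let $x\in W_3$ and $S(x,y)>0$. Then $y\in I_x$. Since $I_x$ contains $0$ or $1$, it contains $[0,y]$ or $[y,1]$. Hence $y$ lies in
\[
Y:=\Big\{y:\ \min\Big\{\int_0^yF,\int_y^1F\Big\}<\frac2{c_0A}\Big\}.
\]
It follows that $\int_{W_3}SF\le\int_YF\le4/(c_0A)$. Therefore
\[
\int_{W_3}|D|\lesssim|z|\int_{W_3}(SF+TF)\lesssim\frac{|z|}A\lesssim\theta^{1/4}\log(1/\theta)\,\cE .
\]
This proves \eqref{goal}.
\end{proof}

\subsection{The maximal function in one cell}

For $r\in[0.6,0.95]$ and $x,y\in[0,1]$, set
\[
a_r(t):=\frac{1-r}{2r(1-|t|)^2}\,\chi_{(-r,r)}(t),\qquad
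K_r(x,y):=a_r(x-y)+a_r(x+y)+a_r(2-x-y).
\]
Thus $K_r$ is convolution with the probability density $a_r$, reflected at $0$ and $1$. It is symmetric, doubly stochastic, and comparable to $\chi_{\{|x-y|<r\}}$. The density $a_r$ is chosen so that, for $t\in[0,1)$,
\begin{equation}\label{diag}
\int_0^{1-t}K_r(u,u+t)\,du=(1-t)a_r(t)+\int_t^\infty a_r=\frac1{2r}\chi_{[0,r)}(t).
\end{equation}
For $g\ge0$ on $[0,1]^d$, put
\[
\mathcal Mg:=\sup\{K_r^{\otimes d}g:\ r\in[0.6,0.9]\cap\mathbb Q\}.
\]
Let $E_l$ denote averaging over dyadic cubes of side $2^{-l}$, in any dimension.

\begin{proposition}\label{prop:cell}
Let $g\ge0$ be integrable on $[0,1]^d$.
\begin{enumerate}
\item If $E_lg\le2^l$ for all $l\ge1$, then $\mathcal Mg\le C+G$, where $G\ge0$ and
\[
\|G\|_1\lesssim\sum_{l\ge1}2^{-l/4}\big\|\sqrt{E_lg}-1\big\|_2^2 .
\]
\item If $k\ge2$ and $E_lg\le\exp\big(18(k\log k+2^{l/4})\big)$ for all $l\ge1$, then $\mathcal Mg\le Cke^{-k}+G$, where $G\ge0$ and $\|G\|_1\lesssim k\|g\|_1$.
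\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: discretization.} Let $l_*$ be a large absolute constant. For $l\ge l_*$ and $r\in[0.6,0.9]$, put
\[
r_l:=2^{-l}(\lceil2^lr\rceil+5)\le0.95,\qquad T_{l,r}:=E_lK_{r_l}E_l .
\]
The kernel $T_{l,r}$ is obtained by averaging $K_{r_l}$ over dyadic squares of side $2^{-l}$. The corresponding averages of $\chi_{\{|x-y|<r_l\}}$ equal $0$, $\frac12$ or $1$, so $T_{l,r}$ is admissible.

Let $s\in\{r,r_{l+1}\}$. Then $2\cdot2^{-l}\le r_l-s\le6\cdot2^{-l}$, and hence $a_s(t)\le(1+C2^{-l})a_{r_l}(t')$ whenever $|t-t'|\le2\cdot2^{-l}$. So on each of the dyadic squares, $\sup K_s\le(1+C2^{-l})\inf K_{r_l}$. With $\eta_l:=C2^{-l}$ we obtain the pointwise inequalities of kernels
\begin{equation}\label{dom}
(1-\eta_l)K_r\le T_{l,r},\qquad(1-\eta_l)T_{l+1,r}\le T_{l,r}.
\end{equation}
Since $d$ is finite, the first gives
\begin{equation}\label{liminf}
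K_r^{\otimes d}g\le\liminf_{l\to\infty}T_{l,r}^{\otimes d}g .
\end{equation}

\emph{Step 2: comparison of consecutive levels.} By \eqref{dom}, Lemma~\ref{lem:key} applies to $T=T_{l,r}$ and $S=(T_{l,r}-(1-\eta_l)T_{l+1,r})/\eta_l$. Let $\Pi(z):=T_z^{\otimes d}$ and $\zeta:=\eta_l/(1-\eta_l)$. Then
\[
\Pi(0)=T_{l,r}^{\otimes d},\qquad\Pi(-\zeta)=T_{l+1,r}^{\otimes d},
\]
and $\Pi(z)$ is doubly stochastic for $z\in[0,1]$. Fix a starting level $l_0\ge l_*$ and put $b_l:=(l-l_0+1)^2$. We have $b_l\zeta\le1$ if $l_*$ is large. Define
\[
R_{l,r}:=\Pi(-\zeta)+b_l^{-1}\Pi(b_l\zeta)-(1+b_l^{-1})\Pi(0).
\]
Then $R_{l,r}1=0$ and $R_{l,r}=R_{l,r}E_{l+1}$. Because $\Pi(b_l\zeta)g\ge0$,
\[
T_{l+1,r}^{\otimes d}g\le(1+b_l^{-1})T_{l,r}^{\otimes d}g+|R_{l,r}g| .
\]
We iterate this, using \eqref{liminf} and $\prod_{l\ge l_0}(1+b_l^{-1})<4$, and get
\begin{equation}\label{chain}
\mathcal Mg\le4\sum_{T\in\mathcal T}T^{\otimes d}g+4\sum_{l\ge l_0}\sum_{R\in\mathcal D_l}|RE_{l+1}g| ,
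\end{equation}
where $\mathcal T=\{T_{l_0,r}\}_r$ and $\mathcal D_l=\{R_{l,r}\}_r$. These sets have at most $2^{l_0}$ and $2^{l+1}$ elements, respectively.

Suppose that $T_z$ is a contraction on $L^p([0,1])$ for $|z|\le\rho$. By Fubini's theorem, the polynomial $\Pi(z)$ is then a contraction on $L^p([0,1]^d)$ in the same disc. By Cauchy's estimate, its coefficient of $z^j$ has norm at most $\rho^{-j}$. The constant and linear terms cancel in $R_{l,r}$. Hence $\|R_{l,r}\|\le4(b_l\zeta/\rho)^2$ if $b_l\zeta\le\rho/2$. Otherwise we use the trivial bound $4$. In both cases,
\begin{equation}\label{norm}
\|R_{l,r}\|_{L^p\to L^p}\lesssim b_l^2\,4^{-l}\rho^{-2}.
\end{equation}

\emph{Step 3: proof of \textup{(1)}.} Take $l_0=l_*$, $p=2$ and $\rho=c_1$. The first term in \eqref{chain} is bounded by a constant, since $E_{l_*}g\le2^{l_*}$. Call the second term $\Gamma$. From $R1=0$ and $|E_lg-1|\le2^{1+l/2}|\sqrt{E_lg}-1|$ we get
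\[
\|\Gamma\|_2\lesssim\sum_{l\ge1}l^42^{-l/2}\big\|\sqrt{E_lg}-1\big\|_2 .
\]
As $\Gamma\le1+\Gamma^2$, we may take $G=\Gamma^2$ and apply the Cauchy--Schwarz inequality.

\emph{Step 4: proof of \textup{(2)}.} Take $l_0=l_*+\lceil\log_2k\rceil$. The first term in \eqref{chain} has integral $O(k\|g\|_1)$. At level $l$, set
\[
h_l:=\max\{18,1/\theta_0\}\,(k\log k+2^{(l+1)/4}),\qquad\theta=1/h_l,\qquad p=1+\theta .
\]
Then $E_{l+1}g\le e^{h_l}$, so $\|E_{l+1}g\|_p^p\le e\|g\|_1$. Since $h_l\ge k$, Lemma~\ref{lem:key} provides $\rho$ with $\rho^{-1}\lesssim h_l/\log h_l\lesssim k+2^{l/4}$. By \eqref{norm}, each $R\in\mathcal D_l$ has $L^p$ norm at most
\[
N_l:=Cb_l^24^{-l}(k+2^{l/4})^2,\qquad\text{and}\qquad\sum_{l\ge l_0}2^lN_l\lesssim k .
\]
With $\sigma_l:=N_le^{-h_l}$ we have $|Rg|\le\sigma_l+\sigma_l^{-\theta}|Rg|^p$ and
\[
\int\sigma_l^{-\theta}|Rg|^p\le eN_l\|E_{l+1}g\|_p^p\le e^2N_l\|g\|_1 .
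\]
Since $\sum_l2^l\sigma_l\lesssim ke^{-k}$, summation in \eqref{chain} completes the proof.
\end{proof}

\subsection{Summing over scales. Proof of Theorems~\ref{thm:cubes} and~\ref{thm:torus}(1)}

\begin{proof}[Proof of Theorem~\ref{thm:torus}\textup{(1)}]
We verify \eqref{H}. Let $g\ge1$ be bounded.

\emph{Step 1: random grids.} Every radius in $2^{-n}[\frac15,\frac25]$ can be written as $r\ell_n$, with $r\in[0.6,0.9]$, $\ell_n=2^{-n}/q$ and $q\in\{2,3\}$. We treat each $q$ separately and, by continuity, use rational $r$ only.

For $\tau\in\tom$, let $\mathcal F_n$ be the partition of $\tom$ into the cells
\[
\tau+\prod_{i\le d_n}[j_i\ell_n,(j_i+1)\ell_n)\times\T^{d_n,\omega}.
\]
These partitions are nested. On each cell, we integrate out the variables beyond the first $d_n$, rescale the others to $[0,1]^{d_n}$, and apply $K_r^{\otimes d_n}$. This defines an operator $K^\tau_{n,r}$ on $\tom$. By \eqref{diag}, applied in each variable, $\int_{\tom}K^\tau_{n,r}g(x)\,d\tau$ is exactly the average of $g$ on $x+(-r\ell_n,r\ell_n)^{d_n}\times\T^{d_n,\omega}$.

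Put $\mathcal M_ng:=\sup_rK^\tau_{n,r}g$. By Jensen's inequality, it suffices to show for each fixed $\tau$ that
\begin{equation}\label{fixed}
\int\Big(\sup_n\mathcal M_ng-C\Big)_+\lesssim H(g).
\end{equation}

\emph{Step 2: the jumps of the martingale.} Let $g_n=\E(g\,|\,\mathcal F_n)$, and define
\[
\Delta_n:=\log^+\frac{g_n}{g_{n-1}},\qquad V:=\sum_{n\ge1}\Delta_n\chi_{\{\Delta_n\ge1/2\}} .
\]
With $t=g_n/g_{n-1}$ we have $H(g_n)-H(g_{n-1})=\int g_{n-1}(t\log t-t+1)$. Since $t\log t\lesssim t\log t-t+1$ for $t\ge\sqrt e$, it follows that
\begin{equation}\label{V}
\int gV\lesssim H(g).
\end{equation}
For $n\ge0$, set
\[
B_n:=\bigcup_{l\ge1}\{g_{n+l}>2^lg_n\},\qquad
k_n:=\sum_{i\ge1}\frac{\Delta_{n+i}}{\log\Delta_{n+i}}\,\chi_{\{\Delta_{n+i}>e2^{i/4}\}} .
\]
On $B_n$, the terms of $V$ with indices $n+1,\dots,n+l$ have average greater than $\log2-\frac12>\frac16$ for some $l$. The maximal inequality on the integers therefore gives $\sum_n\chi_{B_n}\lesssim V$. A jump $\Delta_j>e$ appears in $k_n$ for at most $6\log\Delta_j$ values of $n$. Thus, pointwise,
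\begin{equation}\label{count}
\sum_{n\ge0}(\chi_{B_n}+k_n)\lesssim V .
\end{equation}

Suppose that $k_n\le k$ at some point, where $k\ge2$. Each jump $\Delta$ counted in $k_n$ satisfies $\sqrt\Delta\le\Delta/\log\Delta\le k$, so these jumps add up to at most $2k\log k$. The other jumps $\Delta_{n+i}$ with $i\le l$ add up to at most $e\sum_{i=1}^l2^{i/4}\le18\cdot2^{l/4}$. Hence
\begin{equation}\label{height}
g_{n+l}\le g_n\exp\big(18(k\log k+2^{l/4})\big)\qquad\text{on }\{k_n\le k\},\quad l\ge1.
\end{equation}

\emph{Step 3: one scale.} Fix $n$ and split $g=\sum_{j\ge0}g\chi_{X_j}$ a.e., where
\[
X_0=B_n^c,\qquad X_1=B_n\cap\{k_n\le2\},\qquad X_j=B_n\cap\{2^{j-1}<k_n\le2^j\}\quad(j\ge2).
\]
The average of $g\chi_{X_j}$ on a cell of $\mathcal F_{n+l}$ is at most $g_{n+l}$, and it vanishes unless the cell meets $X_j$. So it is at most $2^lg_n$ if $j=0$, and it obeys the bound in \eqref{height} with $k=2^j$ if $j\ge1$. Inside the cells of $\mathcal F_n$, the operator $E_l$ becomes a conditional expectation $E_{n,l}$ with respect to a partition lying between $\mathcal F_n$ and $\mathcal F_{n+l}$. The same bounds therefore hold for $E_{n,l}(g\chi_{X_j})$.

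On each cell of $\mathcal F_n$ we can now apply Proposition~\ref{prop:cell} to $g\chi_{X_j}/g_n$, using part (1) for $j=0$ and part (2) for $j\ge1$. Since $\sum_j2^je^{-2^j}<\infty$, we obtain $\mathcal M_ng\le Cg_n+G_n$, where $G_n\ge0$ and
\[
\int G_n\lesssim\int_{B_n}g\,(1+k_n)+\sum_{l\ge1}2^{-l/4}\Big\|\sqrt{E_{n,l}(g\chi_{X_0})}-\sqrt{g_n}\Big\|_2^2 .
\]
The quantity $(\sqrt a-\sqrt b)^2$ is bounded both by $|a-b|$ and by $a\log(a/b)-a+b$. Thus
\begin{align*}
\Big\|\sqrt{E_{n,l}(g\chi_{X_0})}-\sqrt{E_{n,l}g}\Big\|_2^2&\le\int_{B_n}g,\\
\Big\|\sqrt{E_{n,l}g}-\sqrt{g_n}\Big\|_2^2&\le H(g_{n+l})-H(g_n).
\end{align*}

\emph{Step 4: all scales.} We have $\sum_n(H(g_{n+l})-H(g_n))\le lH(g)$. Together with \eqref{V} and \eqref{count}, this gives $\sum_n\int G_n\lesssim H(g)$. Finally,
\[
\sup_n\mathcal M_ng\le C\sup_ng_n+\sum_nG_n,
\]
and \eqref{fixed} follows from Lemma~\ref{lem:doob} applied to Doob's maximal operator.
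\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cubes}]
Take $d_n=d$ for all $n$ in Theorem~\ref{thm:torus}(1). This gives \eqref{W} on $\R^d$ for radii at most $\frac25$ and functions supported in $(-\frac1{20},\frac1{20})^d$. Dilation and monotone convergence remove both restrictions. The upper bound on $L^p$ follows from Lemma~\ref{lem:reduce}.

For the lower bound, testing on $f(x_1)\chi_{[-N,N]^{d-1}}(x_2,\dots,x_d)$ with $N\to\infty$ shows that the norm of $M_d$ is at least that of $M_1$. Since $M_1\chi_{(0,1)}(x)\ge1/(2x)$ for $x>1$, the latter is at least $\max\{1,\frac12(p-1)^{-1/p}\}\gtrsim p/(p-1)$.
\end{proof}

\section{The centered Rubio de Francia basis}\label{sec:rdf}

In this section $\kappa_s$ is the uniform probability density on $(-s/2,s/2)\subset\T$.

\subsection{Intermediate boxes. Proof of Theorem~\ref{thm:torus}(2)}

\begin{proof}
Let $g\ge1$ be bounded, and put $u_n:=A_{n^2}g$ and $u_n':=A_{n^2+n}g$. For $m<m'$, the function $A_mg$ is a convolution of $A_{m'}g$ with a probability measure. So $H(A_mg)$ is nondecreasing in $m$ and at most $H(g)$. Estimate \eqref{H} for $\mathcal Q_{\mathbf d}$ with $d_n=n+1$, together with Lemma~\ref{lem:doob} for $u_0=\int g$, gives
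\begin{equation}\label{lac}
\int\Big(\sup_{n\ge0}u_n-C\Big)_+\lesssim H(g).
\end{equation}
We must treat the boxes between $V_{n^2}$ and $V_{(n+1)^2}$, $n\ge1$.

For $1\le j\le n$ we have $\kappa_{2^{-j}}\le2\,\kappa_{2^{-j}}*\kappa_{2^{-n}}$. Hence $A_{n^2+j}g$ is at most twice the Hardy--Littlewood maximal function of $u_n'$ in the variable $x_{n+1}$. The mean of $u_n'$ in this variable is $u_n$. Lemma~\ref{lem:doob}, applied with the other variables fixed, yields
\begin{equation}\label{first}
\int\Big(\max_{1\le j\le n}A_{n^2+j}g-8u_n\Big)_+\lesssim H(u_n')-H(u_n)\le H(u_{n+1})-H(u_n).
\end{equation}

For the remaining boxes, let $h=2^{-n-2}$ and $z:=\int_\T u_{n+2}\,dx_{n+2}$. Give $\{-1,1\}^{n+1}$ the uniform probability. For $y\in\tom$ consider the function $\varepsilon\mapsto z(y+h\varepsilon)$, where only the first $n+1$ variables are shifted. Let $Z_{y,l}(\varepsilon)$ be its conditional expectation given $\varepsilon_1,\dots,\varepsilon_l$. We claim that
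\begin{equation}\label{dil}
A_{n^2+n+l}\,g(x)=\E_\varepsilon\,Z_{x-h\varepsilon/2,\,l}(\varepsilon),\qquad0\le l\le n+1.
\end{equation}
Indeed, the right side averages $z$ over independent shifts of the variables. The shift of $x_i$ is uniform on $\{\pm h/2\}$ if $i\le l$, and uniform on $\{\pm h/2,\pm3h/2\}$ if $l<i\le n+1$. Convolving $\kappa_h$ with these laws gives $\kappa_{2h}$ and $\kappa_{4h}$, as required.

Apply Jensen's inequality in \eqref{dil}, change variables to $y=x-h\varepsilon/2$, and use Lemma~\ref{lem:doob} for each martingale $(Z_{y,l})_l$. With $\nu$ the law of $h\varepsilon$, we get
\begin{align}
\int\Big(\max_lA_{n^2+n+l}\,g-4u_n'\Big)_+dx&\le\int\E_\varepsilon\Big(\max_lZ_{y,l}-4Z_{y,0}\Big)_+dy\notag\\
&\lesssim H(z)-H(\nu*z)\le H(u_{n+2})-H(u_n).\label{second}
\end{align}
The last step holds because $u_n'$, and hence $u_n$, is an average of translates of $\nu*z$. The right sides of \eqref{first} and \eqref{second} sum in $n$ to $O(H(g))$. Combined with \eqref{lac}, this proves \eqref{H} for $\mathcal R_c$.
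\end{proof}

\subsection{Sharpness. Proof of Theorem~\ref{thm:counter}}

\begin{proof}
Fix an integer $J\ge2$, and put $n=2^J$, $s=2^{-n-1}$ and $\delta=J^{-2}$. Let $a_0$ and $b_0$ be the $4s$-periodic measures on $\T$ such that, in $[0,4s)$, the first has atoms of mass $s$ at $s/2$ and $3s/2$, and the second has an atom of mass $2s$ at $3s$. Both have total mass $\frac12$. With $P=(0,2s)+4s\mathbb Z$, we have a.e.
\[
\kappa_s*a_0=\chi_P,\qquad\kappa_{2s}*b_0=\chi_{P^c},\qquad
\kappa_{2s}*a_0=\tfrac12\chi_{(-s/2,3s/2)}+\tfrac12\chi_{(s/2,5s/2)},
\]
the last function being extended periodically. Set
\[
a=\kappa_{\delta s}*a_0,\qquad b=\kappa_{\delta s}*b_0,\qquad\tilde a=\kappa_{2s}*a,\qquad\tilde b=\kappa_{2s}*b .
\]
Then $a+b\le3/\delta$, $\tilde a,\tilde b\le1$, $\int\tilde a^2\le\frac38$ and $\int\tilde b^2\le\frac12$. Also $\int_{P^c}\tilde a=\frac18$, because $\kappa_{2s}*a_0$ is constant within distance $s/2$ of $\partial P$. Outside a set of measure at most $\delta$, we still have $\kappa_s*a=\chi_P$ and $\tilde b=\chi_{P^c}$.

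Define functions $f_j$ of $2^j-1$ variables, $0\le j\le J$, by $f_0=1$ and
\[
f_j(x',t,x'')=b(t)f_{j-1}(x')+a(t)f_{j-1}(x'').
\]
Each has integral $1$, and $f_J\le(3J^2)^J$. For $0\le l\le2^j-1$, convolve $f_j$ with $\kappa_s$ in the first $l$ variables and with $\kappa_{2s}$ in the others. Let $U_j$ be the maximum of these functions over $l$, and let $W_j$ be the one with $l=0$. Then $U_J\le\max_{0\le l\le n+1}A_{n^2+n+l}f_J$.

We regard the variables as independent uniform random points of $\T$. From $W_j=\tilde b(t)W_{j-1}(x')+\tilde a(t)W_{j-1}(x'')$ we get $\E W_j=1$ and $\E W_j^2\le\frac78\E W_{j-1}^2+1$. Hence $\E W_j^2\le8$. Define $Y_0=1$ and
\[
Y_j(x',t,x''):=\begin{cases}Y_{j-1}(x''),&t\in P,\\ Y_{j-1}(x')+\tilde a(t)W_{j-1}(x''),&t\notin P.\end{cases}
\]
Unless $t$ is in the exceptional set, $U_j$ satisfies the same recursion with $\ge$ in place of $=$. To see this, use the values $l\ge2^{j-1}$ when $t\in P$, and $l<2^{j-1}$ otherwise. By induction, $\mathbb P(U_J<Y_J)\le J\delta=1/J$.

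The variable $Y_j$ has the law of $Y_{j-1}+\gamma W_{j-1}$, where $Y_{j-1}$, $W_{j-1}$ and $\gamma=\tilde a\chi_{P^c}$ are taken independent. As $\E\gamma^2\le\E\gamma=\frac18$, we find $\E Y_J=1+J/8$ and $\operatorname{Var}Y_J\le J$. Chebyshev's inequality gives
\[
\mathbb P(U_J<J/16)\le257/J .
\]

Let $F_k$ be the function $f_J$ constructed for $J=2^k$, and put $f:=\sum_{k\ge1}k2^{-k}F_k$. By the Borel--Cantelli lemma, for a.e.\ $x$ and all large $k$ there is $m\ge k$ with $A_mf(x)\ge k/16$. So the upper derivative of $f$ is infinite a.e. Since $\|F_k\|_1=1$, the Luxemburg norm of $F_k$ for the Young function $t\log^\alpha(e+t)$ is at most $\log^\alpha(e+\|F_k\|_\infty)\lesssim(k2^k)^\alpha$. Hence the series converges in $L(\log L)^\alpha$ for every $\alpha<1$.
\end{proof}

\section{The weak type constant. Proof of Theorem~\ref{thm:weak}}\label{sec:weak}

Let $\cA_s$ be the centered average on cubes of side $s$ in $\R^d$. For $0\le f\in L^1(\R^d)$, put $v_s:=\min\{\cA_sf,1\}$.

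\begin{lemma}\label{lem:energy}
For $m\in\{3,5,7\}$ we have $\int_0^\infty\|v_s-v_{ms}\|_2^2\,\frac{ds}s\lesssim\|f\|_1$.
\end{lemma}

\begin{proof}
Let $\varphi(t)=\min\{t,1\}$, $\Phi(t)=\int_0^t\varphi$, and $\Lambda(s)=\int\Phi(\cA_sf)\in[0,\|f\|_1]$. Since $0\le\varphi'\le1$,
\[
\Phi(a)-\Phi(b)-\varphi(b)(a-b)\ge\tfrac12(\varphi(a)-\varphi(b))^2 .
\]
We have $\cA_{ms}f=\nu*\cA_sf$, where $\nu$ is the uniform probability on $s\{-\frac{m-1}2,\dots,\frac{m-1}2\}^d$. Take $a=\cA_sf(x+y)$ and $b=\cA_{ms}f(x)$, integrate, and apply Plancherel's theorem:
\begin{align*}
2(\Lambda(s)-\Lambda(ms))&\ge\iint|v_s(x+y)-v_{ms}(x)|^2\,d\nu(y)\,dx\\
&=\int\frac{1+\hat\nu}2|\hat v_s-\hat v_{ms}|^2+\frac{1-\hat\nu}2|\hat v_s+\hat v_{ms}|^2 .
\end{align*}
The function $\hat\nu$ is a product of factors lying in $[-1+\frac2m,1]$, so it takes values in this interval. Thus $\|v_s-v_{ms}\|_2^2\le2m(\Lambda(s)-\Lambda(ms))$. The integral of the right side against $ds/s$ telescopes, and is at most $2m\log m\,\|f\|_1$.
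\end{proof}

Let $\Sigma_l$ be the set of triples $\beta$ of nonnegative integers with sum $|\beta|=l$. It has $(l+1)(l+2)/2$ elements. The next lemma is the argument of \cite{LP}.

\begin{lemma}\label{lem:polya}
For every real function $h$ on triples and every $n\ge0$,
\[
h(0)-\frac1{\#\Sigma_n}\sum_{\beta\in\Sigma_n}h(\beta)\le\Big(2\sum_{|\beta|<n}\sum_{i=1}^3|h(\beta+e_i)-h(\beta)|^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Consider the Markov chain $(X_l)$ which starts at $0$ and moves from $\beta$ to $\beta+e_i$ with probability $(\beta_i+1)/(|\beta|+3)$. By induction, $X_l$ is uniform on $\Sigma_l$. So
\[
\E|h(X_{l+1})-h(X_l)|\le\Big(\frac1{\#\Sigma_l}\sum_{\beta\in\Sigma_l}\sum_{i=1}^3|h(\beta+e_i)-h(\beta)|^2\Big)^{1/2}.
\]
Sum over $l<n$, and use the Cauchy--Schwarz inequality with $\sum_{l\ge0}1/\#\Sigma_l=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
By homogeneity, it suffices to show that $|\{M_df>e\}|\lesssim d\|f\|_1$ for $f\ge0$. Perform a Calder\'on--Zygmund decomposition at height $\frac14$, bisecting one side at a time as in the basis $\mathcal R_0$ of \cite{FR}. This gives disjoint boxes $Q$, each with sides $\ell_Q$ or $2\ell_Q$, such that $\sum|Q|\le4\|f\|_1$ and $f\le\frac12+b$. Here $b=\sum b_Q$, each $b_Q$ is supported in $Q$ and has mean zero, and $\sum\|b_Q\|_1\le2\|f\|_1$.

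Enlarge each $Q$ concentrically by adding $\ell_Q/d$ to every side, and let $\Omega$ be the union of the enlarged boxes. Then $|\Omega|\le4e\|f\|_1$. For $s\le\ell_Q/d$, the function $\cA_sb_Q$ vanishes outside $\Omega$. For all $s$, cancellation gives $\|\cA_sb_Q\|_1\le\min\{1,2d\ell_Q/s\}\|b_Q\|_1$. Hence
\begin{equation}\label{cz}
\int_{\Omega^c}\int_0^\infty|\cA_sb|\,\frac{ds}s\,dx\lesssim\log(2d)\,\|f\|_1 .
\end{equation}

Let $x\notin\Omega$ and $\cA_{s_0}f(x)>e$. Then $v_s(x)=1$ for all $s\in I:=[s_0,e^{1/d}s_0)$. Put $n=\lfloor\log_7d\rfloor$ and $q_\beta=3^{\beta_1}5^{\beta_2}7^{\beta_3}$. For $s\in I$, apply Lemma~\ref{lem:polya} to $h(\beta)=v_{q_\beta s}(x)\le\frac12+|\cA_{q_\beta s}b(x)|$. Using $\sqrt t\le\frac14+t$, we obtain
\[
\frac14\le2\sum_{|\beta|<n}\ \sum_{m\in\{3,5,7\}}|v_{q_\beta s}(x)-v_{mq_\beta s}(x)|^2+\frac1{\#\Sigma_n}\sum_{\beta\in\Sigma_n}|\cA_{q_\beta s}b(x)| .
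\]
The numbers $q_\beta$ with $|\beta|\le n$ are distinct odd integers not exceeding $d$. Any two of them differ by a factor of at least $1+2/d\ge e^{1/d}$, so the intervals $q_\beta I$ are disjoint. Integration over $I$ against $ds/s$ therefore yields
\[
\frac1{4d}\le2\sum_{m\in\{3,5,7\}}\int_0^\infty|v_s(x)-v_{ms}(x)|^2\,\frac{ds}s+\frac1{\#\Sigma_n}\int_0^\infty|\cA_sb(x)|\,\frac{ds}s .
\]
Now integrate over $x\in\{M_df>e\}\setminus\Omega$. Since $\#\Sigma_n\gtrsim\log(2d)$, Lemma~\ref{lem:energy} and \eqref{cz} show that this set has measure $O(d\|f\|_1)$.
\end{proof}

\section{Open questions}\label{sec:open}

Theorem~\ref{thm:cubes} determines the $L^p$ norms of $M_d$ up to absolute constants. At $p=1$, a gap remains between Theorem~\ref{thm:weak} and the lower bound of \cite{IS}.

\begin{question}
Is there $c>0$ such that $\Theta_d\lesssim d^{1-c}$?
\end{question}

Our proofs use the fact that the active sides of each box, with at most one exception, have comparable lengths.

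\begin{question}
Does \eqref{W} hold, with an absolute constant, for the centered basis generated by an arbitrary nested family of boxes in $\tom$?
\end{question}

\end{document}
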